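\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=3cm]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\Fq}{\mathbb{F}_q}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\bj}{\mathbf{j}}
\newcommand{\DR}{\mathrm{R}}
\newcommand{\pD}{{}^p\mathrm{D}}
\newcommand{\MS}{\mathrm{SS}}
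\newcommand{\Pol}{\mathrm{Pol}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\sgn}{\mathrm{sgn}}
\newcommand{\lr}{\longrightarrow}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\re}{Re}

\title[Square-root error terms for the Bateman--Horn conjecture]
{Vanishing cycles and square-root error terms for the Bateman--Horn conjecture over large finite fields}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{document}

\begin{abstract}
We study the simultaneous prime values of polynomials $F_i(t,f(t))$, where $f$ runs through an interval of $q^n$ elements of $\Fq[t]$, and show that the Bateman--Horn formula with its full singular series holds with error $O(q^{n/2+1})$, provided that the characteristic is large in terms of $n$ and the degrees. The previous general bound was $O(q^{n-1/2})$. The formula is an application of a Lefschetz theorem for polynomials whose graphs meet a plane curve at marked points.
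\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

The Bateman--Horn conjecture~\cite{BH} predicts how often several polynomials take prime values at the same time. Its analogue over $\Fq[t]$ is known to first order as $q\to\infty$. However, the known error term is larger than the effect of the singular series, which is the arithmetic content of the conjecture. In this paper, we will show that in large characteristic the singular series gives the correct answer up to the square root of the main term, multiplied by a single factor $q$.

Let $F_1,\dots,F_k\in\Fq[t,X]$ be pairwise non-associate irreducible polynomials of positive degree in $X$, and set $F:=F_1\cdots F_k$. For $f_0\in\Fq[t]$ and $n\geq 1$, consider the interval
\[I:=\{f\in\Fq[t]\ |\ \deg(f-f_0)<n\}.\]
We assume that the values of $F$ have constant degree, in the following sense:
\begin{itemize}
\item[$(\ast)$] the polynomials $F(t,f(t))$, for $f\in\overline{\mathbb{F}}_q[t]$ with $\deg(f-f_0)<n$, are non-zero and have the same degree.
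\end{itemize}
This holds whenever $\deg f_0\geq n$ and $\deg f_0>\deg_tF$. The basic example is $f_0=t^n$, for which $I$ is the set of monic polynomials of degree $n$. For a prime (i.e.\ monic irreducible) $P\in\Fq[t]$, we set $|P|:=q^{\deg P}$ and denote by $\rho(P)$ the number of roots of $F(t,X)$ in $\Fq[t]/(P)$. The singular series is
\[\fS:=\prod_P\frac{1-\rho(P)/|P|}{(1-1/|P|)^k},\]
where the primes are ordered by degree. We denote by $\Lambda$ and $\mu$ the von Mangoldt and M\"obius functions of $\Fq[t]$, extended so as to be invariant under $\Fq^\times$. The conjecture says that $\sum_{f\in I}\prod_i\Lambda(F_i(t,f))$ is close to $\fS q^n$.

For bounded degrees and $q\to\infty$, this was proved with error $O(q^{n-1/2})$ by Pollack~\cite{Pol} and Bary-Soroker~\cite{BS1} for polynomials independent of $t$, by Bender--Pollack~\cite{BP} and Bary-Soroker~\cite{BS2} for the prime tuples $F_i=X+h_i$, and by Entin~\cite{En1,En2} for general $F_i$ under mild conditions (see~\cite{Ben} for explicit constants). These proofs compute a Galois group and apply the Chebotarev density theorem, so they determine only the top cohomology group of the relevant variety. For prime tuples we have $\fS=1+O(q^{-1})$, and such an error term cannot distinguish $\fS$ from $1$.

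For prime pairs, the coefficient of $q^{-1}$ in $\fS$ was detected by Keating and Roditty-Gershon~\cite{KRG} and by Gorodetsky--Sawin~\cite{GS}, after an additional average over the leading coefficient. The same formula without that average is a case of \cite[Conjecture~1]{GS}. Bary-Soroker--Stix~\cite{BSS} discussed the expectation of square-root cancellation for prime tuples, and computed the case of the pairs $(f,f+1)$ for $n\leq 3$. For primes in short intervals, i.e.\ for $F=X$, a square-root error term in large characteristic is due to Sawin~\cite{Saw}. In the different regime where $q$ is fixed and $n\to\infty$, Sawin--Shusterman~\cite{SS1,SS2} obtained power savings for prime pairs and for quadratic $F$ over suitable fields; see also the recent work of Gou--Wang--Xu~\cite{GWX} on prime pairs. To the best of our knowledge, the exponent $n-1/2$ has not been improved for general prime triples or for general cubic $F$. We will prove the following.

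\begin{thm}[see Section~\ref{secapp}]\label{intro1}
For any $n,e\geq 1$ there exists $p_0=p_0(n,e)$ with the following property. In the situation above, assume that $f_0$ and $F$ have total degree at most $e$ and that $\Fq$ has characteristic at least $p_0$. Then
\[\sum_{f\in I}\Lambda(F_1(t,f))\cdots\Lambda(F_k(t,f))=\fS\,q^n+O_{n,e}(q^{n/2+1}).\]
\end{thm}

No assumption is made on the singularities or the genus of the curve $F=0$. In particular, we obtain the following form of the Hardy--Littlewood conjecture.

\begin{cor}[see Corollary~\ref{count}]
Let $h_1,\dots,h_k\in\Fq[t]$ be distinct polynomials of degree less than $n$. If the characteristic is large in terms of $n$ and $k$, then the number of monic $f$ of degree $n$ such that $f+h_1,\dots,f+h_k$ are all irreducible is
\[\fS\,\frac{q^n}{n^k}+O_{n,k}(q^{n/2+1}).\]
\end{cor}

The exponent $n/2+1$ cannot be replaced in general by anything smaller than $(n+1)/2$ (see Remark~\ref{sharp}). We do not close this gap of $1/2$. Nor do we make $p_0$ explicit, and our result says nothing about fixed $q$ and $n\to\infty$.

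A divisor of degree $J$ of $F(t,f)$ is a choice of $J$ intersection points of the graph of $f$ with the curve $F=0$. If $J\leq n$, passing through $J$ given points imposes independent linear conditions on $f$, and such divisors are easy to count. Our main theorem says that, after a twist by the sign character, these conditions behave as if they were independent for \textit{every} $J$, almost down to the middle degree.

\begin{thm}[see Theorem~\ref{main}]
Over $\CC$, let $Z_J$ be the space of polynomials $f$ with $J$ marked intersection points, and let $Z_0$ be the space of polynomials $f$ with $J$ marked points of the curve, not required to lie on the graph of $f$. Then the Gysin map
\[H^i_c(Z_J;\QQ)^{\sgn}\lr H^{i+2J}_c(Z_0;\QQ)^{\sgn}\]
is an isomorphism for $i\geq n+3$. For the precise definitions, see Section~\ref{secmark}.
\end{thm}

We impose the conditions one at a time. This leads to the vanishing cycles of the function $f\mapsto f(t_0)$. Its critical loci are non-isolated and non-compact, but we show that the cohomology of the vanishing cycles obeys nearly the same bound as for isolated critical points. The use of vanishing cycles to obtain square-root cancellation appears in~\cite{Saw}. We control the behaviour at infinity by a variant of Malgrange's condition (compare Parusi\'nski~\cite{Par}). To verify it, we regard the branches of the curve as almost constant on small discs and count critical points there, an idea familiar from Yamanoi's work on small functions~\cite{Yam}.

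We also apply our results to Chowla's conjecture (see Corollary~\ref{chowla}).

\section{Marked intersection points}\label{secmark}

Let $K$ be a perfect field and $n\geq 1$. We denote by $V$ the vector space of polynomials in $t$ of degree less than $n$, regarded as a variety over $K$. Let $F_1,\dots,F_k\in K[t,X]$ have positive degree in $X$, and set
\[F:=F_1\cdots F_k,\qquad d:=\deg_XF,\qquad G_f(t):=F(t,f(t)).\]
We write $F_X$ for $\partial F/\partial X$. Let $\Delta\in K[t]$ be monic and squarefree, with zero set $\Sigma\subset\overline{K}$.

\begin{defi}
We say that $(F_1,\dots,F_k,\Delta)$ is \textit{admissible} if
\begin{enumerate}
\item[(A1)] for any $a\in\overline{K}\setminus\Sigma$ the polynomial $F(a,X)$ has $d$ distinct roots, and
\item[(A2)] the polynomials $G_f$, for $f\in V(\overline{K})$, are non-zero and have the same degree $N$.
\end{enumerate}
\end{defi}

Assume that these conditions hold. By (A1), the curves
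\[C_i:=\{(t,X)\ |\ F_i(t,X)=0,\ \Delta(t)\neq 0\}\]
are pairwise disjoint and finite \'etale over $\Aff^1\setminus\Sigma$. By (A2), for any factor $F^*$ of $F$ over $\overline{K}$ the degree of $F^*(t,f)$ does not depend on $f$. Neither does its leading coefficient, which is a polynomial function on $V$ without zeros. If $\deg_XF^*\geq 1$, the map $f\mapsto F^*(t,f)$ has finite fibers, and hence
\begin{equation}\label{degn}
\deg F^*(t,f)\geq n.
\end{equation}
We set
\[V^\circ:=\{f\in V\ |\ G_f(a)\neq 0\mbox{ for all }a\in\Sigma\}.\]

Fix $\bj=(j_1,\dots,j_k)\in\ZZ_{\geq 0}^k$, set $J:=j_1+\dots+j_k$, and choose a map $\iota\colon\{1,\dots,J\}\to\{1,\dots,k\}$ which takes each value $i$ exactly $j_i$ times. Let $M$ be the variety of tuples $(x_1,\dots,x_J)$ of points $x_r=(t_r,X_r)\in C_{\iota(r)}$ such that $t_1,\dots,t_J$ are distinct.

\begin{defi}
For $0\leq l\leq J$ we set
\[Z_l:=\{(f,x)\in V^\circ\times M\ |\ f(t_r)=X_r\ (1\leq r\leq l)\}.\]
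We denote by $W_l$ the group of permutations of $\{1,\dots,l\}$ which preserve $\iota$, and set $W:=W_J$.
\end{defi}

The group $W_l$ acts freely on $Z_0$ and on $Z_l,\dots,Z_J$. The class of the origin defines a morphism $\QQ_{\{0\}}\to\QQ_{\Aff^1}(1)[2]$; here we use the classical topology if $K=\CC$, and $\ell$-adic coefficients in general. Its pull-back by the function $f(t_{l+1})-X_{l+1}$ on $Z_l$ gives a $W_l$-equivariant \textit{Gysin map}
\[\gamma_l\colon H^i_c(Z_{l+1})\lr H^{i+2}_c(Z_l)(1).\]
This construction commutes with any base change. The composite $\gamma_0\circ\dots\circ\gamma_{l-1}$ comes from the class of the origin in $\Aff^l$, and so it is also $W_l$-equivariant. We set $\gamma:=\gamma_0\circ\dots\circ\gamma_{J-1}$. The superscript $\sgn$ denotes the isotypic part for the sign character. Over $\CC$ we omit Tate twists.

Finally, we recall some facts on constructible complexes of $\QQ$-vector spaces. For details, see~\cite{Dim} and~\cite{KS}. We write $\pD^{\geq s}$ and $\pD^{\leq s}$ for the perverse $t$-structure, and $\MS(\cF)$ for the micro-support. A complex covector is identified with its real part. For a locally closed subset $Z$, we denote by $\cF_Z$ the restriction to $Z$ extended by zero. On a manifold we set $\cF^\vee:=\DR\mathcal{H}om(\cF,\QQ)$, so that $\MS(\cF^\vee)=-\MS(\cF)$. For a holomorphic function $w$, the vanishing cycle functor is
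\[\phi_w(\cF):=(\DR\Gamma_{\{\re w\geq 0\}}\cF)|_{w=0}.\]
For a complex $\cK$ on $\CC$ and $c\in\CC$, we abbreviate $\phi_{z-c}(\cK)$ to $\phi_c(\cK)$.

\begin{enumerate}
\item[(F1)] If $\cF$ is a $\CC$-constructible sheaf on a complex manifold of dimension $s$, then $\cF\in\pD^{\leq s}$ and $\cF^\vee\in\pD^{\geq s}$. Extension by zero from the complement of a hypersurface is $t$-exact.

\item[(F2)] On $\CC$-constructible complexes, $\phi_w$ is $t$-exact and commutes with Verdier duality. For algebraic $w$ it preserves algebraic constructibility. Locally, it does not change when $w$ is multiplied by a unit. The support of $\phi_w(\cF)$ lies in the set where $dw\in\MS(\cF)$.

\item[(F3)] (\cite[Propositions~5.4.13 and~5.4.14]{KS}) Let $\cF,\cG$ be $\RR$-constructible. If a map $b$ is non-characteristic for $\cF$, then $\MS(b^{-1}\cF)$ lies in the pull-back of $\MS(\cF)$, and $b^{-1}(\cF^\vee)\simeq(b^{-1}\cF)^\vee$. If $\pm\MS(\cF)$ meet $\MS(\cG)$ only in the zero section, then $\MS(\cF\otimes\cG)\subset\MS(\cF)+\MS(\cG)$ and $\DR\mathcal{H}om(\cF,\cG)\simeq\cF^\vee\otimes\cG$.

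\item[(F4)] (\cite[Proposition~6.3.2]{KS}) Let $j$ be the inclusion of the complement of an affine hyperplane $H$ in an open subset of a complex vector space. Any covector of $\MS(j_!\cF)$ at $x\in H$ is a limit of sums $\xi_\nu+\eta_\nu$, where $\xi_\nu\in\MS(\cF)_{x_\nu}$, $x_\nu\to x$, and $\eta_\nu$ is conormal to $H$.

\item[(F5)] (\cite[Corollary~5.4.19]{KS}) Let $h$ be a real $C^1$ function which is proper on the support of $\cF$. If $dh\notin\MS(\cF)$ wherever $a\leq h<b$, then $\DR\Gamma(\{h<b\};\cF)\to\DR\Gamma(\{h<a\};\cF)$ is an isomorphism. With this sign convention, the micro-support of $\QQ_{\{u\leq R\}}$ at a regular boundary point is $\RR_{\leq 0}\,du$.
\end{enumerate}

\section{Tangency divisors}\label{sectan}

In this section, we fix an admissible $(F_1,\dots,F_k,\Delta)$ over $\CC$ with $V^\circ\neq\emptyset$, and a finite subset $T\subset\CC$ containing $\Sigma$. We denote by $\Pol_m$ the affine space of monic polynomials of degree $m$, and by $\Pol$ the disjoint union of these spaces.

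\subsection{Tangency divisors and rigid points}

Set $\Theta:=\prod_{a\in T\setminus\Sigma}(t-a)$. For $f\in V^\circ$, we define its \textit{tangency divisor} to be the monic polynomial
\[D_f:=\gcd\bigl(\Theta G_f,(\Theta G_f)'\bigr).\]
Thus a root $p$ of $G_f$ of multiplicity $m$ occurs in $D_f$ with multiplicity $m$ if $p\in T$, and $m-1$ otherwise.

We extend this notion to $V$ as follows. Write $\Sigma=\{a_1,\dots,a_s\}$, and let $V^{(r)}$ be the set of $f\in V$ such that $G_f(a_i)\neq 0$ for all $i>r$. Then $V^{(0)}=V^\circ$ and $V^{(s)}=V$. The complement of $V^{(r-1)}$ in $V^{(r)}$ is cut out by the parallel hyperplanes $f(a_r)=\zeta$, where $\zeta$ is a root of the non-zero polynomial $F(a_r,X)$. We define closed algebraic subsets $\cD_r\subset V^{(r)}\times\Pol$ by
\begin{align*}
\cD_0&:=\{(f,D)\ |\ D\mbox{ divides }D_f\},\\
\cD_r&:=\overline{\cD_{r-1}}\cup\{(f,(t-a_r)D)\ |\ (f,D)\in\overline{\cD_{r-1}},\ G_f(a_r)=0\},
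\end{align*}
where the closure is taken in $V^{(r)}\times\Pol$. We set $\cD:=\cD_s$. It contains $(f,1)$ for any $f\in V$. Since divisibility by a monic polynomial is a closed condition, we have
\begin{equation}\label{divides}
D\mid\Delta\Theta G_f\quad\mbox{and}\quad D\mid\Delta\cdot(\Theta G_f)'\qquad((f,D)\in\cD).
\end{equation}
In particular, by (A2) the projections $\cD_r\to V^{(r)}$ are proper with finite fibers.

The proof of the next lemma is modelled on the standard argument for relative conormal spaces (compare~\cite{HMS}).

\begin{lem}\label{isotropic}
For any morphism $(f,D)\colon\Gamma\to\cD$ from a smooth irreducible curve, the $\CC[t]$-valued $1$-form $df$ on $\Gamma$ is divisible by $D$.
\end{lem}

\begin{proof}
We prove this for $\cD_r$ by induction on $r$. We may always shrink $\Gamma$. For $r=0$, we may thus assume that the multiplicities of the roots of $\Theta G_f$ are constant. Differentiating the factorization of $G_f$, in which the roots in $T$ do not move, we see that $D_f$ divides $dG_f=F_X(t,f)\,df$. By (A1), $F_X(t,f)$ is prime to $G_f$, and the assertion follows.

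Let $r\geq 1$ and set $a:=a_r$. If the image of $\Gamma$ meets $V^{(r-1)}\times\Pol$, we use the induction hypothesis. Otherwise $h:=f(a)-\zeta$ vanishes on $\Gamma$ for some root $\zeta$ of $F(a,X)$. By the definition of $\cD_r$, it suffices to show that $(t-a)D$ divides $df$ on the smooth part of any irreducible curve $\Gamma'\subset\overline{\cD_{r-1}}\cap\{h=0\}$.

Take an irreducible component of $\overline{\cD_{r-1}}$ containing $\Gamma'$, blow it up along $\Gamma'$, and let $Y$ be a resolution of the result. Then $h$ is not identically zero on $Y$, and it vanishes on a prime divisor $E\subset Y$ which dominates $\Gamma'$. By the induction hypothesis and division by the monic polynomial $D$, we have $df=D\eta$ for a regular $\CC[t]$-valued $1$-form $\eta$ on $Y$. Setting $t=a$, we obtain $dh=D(a)\eta(a)$. As $dh\neq 0$, this implies $\eta(a)\wedge dh=0$. Near a general point of $E$, the function $h$ is a power of a local coordinate $z$ defining $E$. Hence $\eta(a)$ is a holomorphic multiple of $dz$ there, and its pull-back to $E$ is zero. So $(t-a)D$ divides $df$ on $E$, and therefore on $\Gamma'$.
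\end{proof}

Now let $t_0\in\CC\setminus T$. For $f\in V$ we set $m(f):=\ord_{t_0}G_f$. For $D\in\Pol$ we denote by $D^\flat$ the polynomial obtained from $D$ by removing all the factors $t-t_0$.

\begin{defi}
We say that $f\in V$ is \textit{rigid} if $m(f)+\deg D^\flat\geq n$ for some $(f,D)\in\cD$. We say that $f$ is \textit{exceptional} if $m(f)\geq 1$ and $m(f)+\deg D^\flat>n$ for some $(f,D)\in\cD$. We set $\delta(t_0):=1$ if there exists an exceptional point, and $\delta(t_0):=0$ otherwise.
\end{defi}

\begin{lem}\label{finite}
For any $t_0\notin T$ there are only finitely many rigid points. Moreover, $\delta(t_0)=0$ for all but finitely many $t_0\notin T$.
\end{lem}

\begin{proof}
Fix $t_0$. The pairs $(f,D)\in\cD$ with $m(f)+\deg D^\flat\geq n$ form a constructible set. If it is infinite, it contains a smooth curve on which $m:=m(f)$ and $\deg D^\flat$ are constant and $f$ is not. On this curve $(t-t_0)^m$ divides $dG_f=F_X(t,f)\,df$, and hence $df$, by (A1). By Lemma~\ref{isotropic}, $df$ is then divisible by $(t-t_0)^mD^\flat$, which has degree at least $n$. So $df=0$, a contradiction.

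Similarly, consider the triples $(f,D,t_0)$ with $m(f)\geq 1$ and $m(f)+\deg D^\flat>n$. Each $f$ occurs in finitely many of them. On a curve of such triples with constant $m$ and $\deg D^\flat$, the form $df$ is divisible by $(t-t_0)^{m-1}D^\flat$, which again has degree at least $n$. Hence there are only finitely many triples.
\end{proof}

\subsection{Micro-supports of the sheaves of roots}

We fix $t_0\notin T$ and translate the coordinate $t$ so that $t_0=0$. Let $\cR_i$ be the proper direct image of the constant sheaf by the quasi-finite map
\[\{(f,p)\in V\times\CC\ |\ F_i(p,f(p))=0,\ p\notin T\cup\{0\}\}\lr V.\]
Its stalk at $f$ has as a basis the distinct roots of $F_i(t,f)$ outside $T\cup\{0\}$. For $l_1,\dots,l_k\geq 0$, we will study the constructible sheaf
\begin{equation}\label{defP}
\cP:=\QQ_{V^\circ}\otimes{\textstyle\bigwedge^{l_1}}\cR_1\otimes\dots\otimes{\textstyle\bigwedge^{l_k}}\cR_k.
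\end{equation}

Let $f_1\in V$. Take an open disc $\Omega$ centered at $0$ whose closure contains no point of $T$ and no non-zero root of $G_{f_1}$. Near $f_1$, the roots outside $\Omega$ span a direct summand $\cR_i^\flat$ of $\cR_i$. A sheaf on a neighborhood of $f_1$ of the form (\ref{defP}), with each $\cR_i$ replaced by $\cR_i^\flat$, will be called an \textit{outer sheaf}. If $m(f_1)=0$, then $\cP$ itself is an outer sheaf near $f_1$. For $D\in\Pol$ we set
\[L(D):=\{\xi\in V^*\ |\ \xi(v)=0\mbox{ for all }v\in V\mbox{ divisible by }D\}.\]

\begin{lem}\label{micro}
For an outer sheaf $\cB$ near $f_1$, we have
\[\MS(\cB)_{f_1}\subset\bigcup_{(f_1,D)\in\cD}L(D^\flat).\]
\end{lem}

\begin{proof}
For $(f,D)\in\cD$ with $f$ near $f_1$, let $D^{\mathrm{out}}$ be the factor of $D$ formed by its roots outside $\Omega$. By (\ref{divides}) it depends continuously on $(f,D)$, and it equals $D^\flat$ for $f=f_1$. We show by induction on $r$ that
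\[\MS(\cB)_f\subset\bigcup_{(f,D)\in\cD_r}L(D^{\mathrm{out}})\qquad(f\in V^{(r)}\mbox{ near }f_1).\]

Let $f\in V^\circ$. Each root $p\notin\Omega$ of $G_f$, of multiplicity $m_p$, defines a holomorphic map $b_p$ from a neighborhood of $f$ to $\Pol_{m_p}$, which sends $\tilde f$ to the factor of $G_{\tilde f}$ with roots near $p$. Identify the tangent space of $\Pol_{m_p}$ with $\CC[t]/(t-p)^{m_p}$. By (A1), the differential of $b_p$ at $f$ is the reduction map followed by multiplication by a unit.

Near $f$, the sheaf $\cB$ is a direct sum of pull-backs by $(b_p)_p$ of external products of exterior powers of the sheaves of roots on the spaces $\Pol_{m_p}$, where the root $p$ is omitted if $p\in T$. If $p\notin T$, the corresponding factor is invariant under translations of $t$. So the covectors in its micro-support at $(t-p)^{m_p}$ annihilate the tangent vector $(t-p)^{m_p-1}$. Hence the micro-support of the external product lies in the dual of $\CC[t]/(D_f^{\mathrm{out}})$. If $\deg D_f^{\mathrm{out}}\leq n$, then $V$ surjects onto this quotient, the map $(b_p)_p$ is non-characteristic at $f$, and (F3) gives $\MS(\cB)_f\subset L(D_f^{\mathrm{out}})$. Otherwise $L(D_f^{\mathrm{out}})=V^*$, and there is nothing to prove.

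Let $r\geq 1$ and $f\in V^{(r)}\setminus V^{(r-1)}$. On $V^{(r)}$, the sheaf $\cB$ is an extension by zero from $V^{(r-1)}$. By (F4) and the induction hypothesis, any $\xi\in\MS(\cB)_f$ is a limit of covectors
\[\xi_\nu+\eta_\nu\in L(D_\nu^{\mathrm{out}})+L(t-a_r)\subset L\bigl((t-a_r)D_\nu^{\mathrm{out}}\bigr),\]
where $(f_\nu,D_\nu)\in\cD_{r-1}$ and $f_\nu\to f$. Passing to a subsequence, we may assume that $D_\nu$ converges to some $D$. Then $\xi\in L((t-a_r)D^{\mathrm{out}})$ and $(f,(t-a_r)D)\in\cD_r$.
\end{proof}

\subsection{An estimate at infinity}

By (A1), near $t=0$ we have
\[F(t,X)=u(t)\prod_{i=1}^d(X-\alpha_i(t)),\]
where $u\in\CC[t]$, $u(0)\neq 0$, and the $\alpha_i$ are convergent power series with distinct constant terms. We call them the \textit{branches}. Let $\alpha$ be a branch and $0\leq m<n$. We also allow $\alpha$ to be a constant different from all $\alpha_i(0)$, but then we require $m=0$. Set
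\[V_m:=\{f\in V\ |\ \ord_0(f-\alpha)\geq m\}.\]
This is an affine subspace of dimension $n-m$. For $f\in V_m$, let $w(f)$ be the coefficient of $t^m$ in $f-\alpha$. We denote by $\|\cdot\|$ the Hermitian norm of the coefficient vector of a polynomial.

\begin{prop}\label{estimate}
Let $c\in\CC$, and assume that $c=0$ if $m=0$. Then there exist $A,\theta,\eta>0$ such that
\[|w(f)-c|\,\frac{\|D^\flat\|}{|D^\flat(0)|}\leq A\,|w(f)-c|^\theta\,(1+\|f\|)\]
for any $(f,D)\in\cD$ with $f\in V_m$ and $0<|w(f)-c|<\eta$.
\end{prop}

\begin{proof}
Let $\epsilon(\tau)\in[0,\infty]$ be the supremum of the left hand side divided by $1+\|f\|$, over the pairs with $|w(f)-c|=\tau$. It is a semialgebraic function of $\tau$, and so it suffices to show that it tends to $0$ with $\tau$. If it does not, there is a semialgebraic path $(f(\tau),D(\tau))$ with $|w-c|=\tau$ along which this ratio stays away from $0$. For small $\tau$, the coefficients of $f$, $D$ and $D^\flat$ are Puiseux series in $\tau$ (see~\cite{BCR}).

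We regard them as elements of the completion $\KK$ of the field of complex Puiseux series. In the rest of the proof, $|\cdot|$ is the non-archimedean absolute value of $\KK$, which is trivial on $\CC$ and satisfies $|\tau|<1$. The relations (\ref{divides}) hold in $\KK[t]$. Moreover $0<|w-c|<1$, so that $w\neq 0$ and $G:=G_f$ has order $m$ at $0$.

Let $g$ be a power series over $\KK$ with bounded coefficients, $|p|<1$ and $0<r<1$. Writing $g=\sum g_i(t-p)^i$, we set $|g|_{p,r}:=\max_i|g_i|r^i$. This depends only on the closed disc $B(p,r)$. We abbreviate $|g|_r:=|g|_{0,r}$ and $|g|_1:=\lim_{r\to 1}|g|_r$. Recall that for $g\neq 0$ the number of zeros in $B(p,r)$ is the largest $i$ at which the maximum is attained, and that it is the right derivative of $\log|g|_{p,r}$ with respect to $\log r$. It does not change if we add to $g$ a series of strictly smaller norm. Since the non-zero integers have absolute value $1$, we have
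\[r\,|g'|_{p,r}=|g-g(p)|_{p,r},\]
and if $g$ has $z\geq 1$ zeros in $B(p,r)$, then $g'$ has $z-1$ zeros there.

Set $R:=\max(1,|f|_1)$. To obtain a contradiction, we will show that
\begin{equation}\label{goal}
|w-c|\,\frac{|D^\flat|_1}{|D^\flat(0)|}<R.
\end{equation}
Let $g:=f-\alpha$, so that $|g(0)|<1$ and $|g|_1\leq R$. Let $z(r)$ be the number of zeros of $g$ in $B(0,r)$, and set
\[\nu(r):=\sum_{G(p)=0,\ 0<|p|\leq r}(\ord_pG-1).\]
We claim that
\begin{equation}\label{count0}
\nu(r)\leq z(r)-m\quad(0<r<1),\quad\mbox{with strict inequality if }|w|<|g|_r<1.
\end{equation}

First assume that $|g|_r<1$. Then $|f-\alpha(0)|<1$ on $B(0,r)$. So on this disc $G$ is a unit times $g$ if $\alpha$ is a branch, and $G$ has no zeros otherwise. Hence $\nu(r)\leq\max(0,z(r)-m-1)$. If $z(r)=m$, then $|g|_r=|w|r^m\leq|w|$. This proves (\ref{count0}) in this case.

Next assume that $|g|_r\geq 1$. Since $|g(0)|<1$, we have $z(r)\geq 1$ and
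\[|g'|_r\geq 1/r>1\geq|\alpha'|_r.\]
Hence $f'$ has $z(r)-1$ zeros in $B(0,r)$, and $r|f'|_r\geq 1$. Let $p\in B(0,r)$ be a root of $G$, say $f(p)=\alpha_i(p)$. As $|f-f(p)|_{p,r}\geq 1$, there is a unique $s\leq r$ with $|f-f(p)|_{p,s}=1$. Let $B_p$ be the open disc of radius $s$ about $p$. It is the largest disc containing $p$ on which $|f-\alpha_i(0)|<1$. Therefore any two of the discs $B_p$ are equal or disjoint, and on $B_p$ the polynomial $G$ is a unit times $f-\alpha_i$. For $s'<s$ close to $s$ we have $|f'|_{p,s'}>1\geq|\alpha_i'|_{p,s'}$. So $f'$ and $(f-\alpha_i)'$ have the same number of zeros in $B_p$. Summing over the distinct discs $B_p$, we obtain
\[\sum_{G(p)=0,\ |p|\leq r}(\ord_pG-1)\leq z(r)-1.\]
If $m\geq 1$, the root $p=0$ contributes $m-1$ to the left hand side. This proves (\ref{count0}).

The points of $T$ have absolute value $1$. So by (\ref{divides}), a root $p$ of $D^\flat$ with $|p|<1$ has multiplicity at most $\ord_pG-1$. Hence
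\begin{equation}\label{jensen}
\log\frac{|D^\flat|_1}{|D^\flat(0)|}\leq\int_0^1\nu(r)\frac{dr}{r}\leq\int_0^1(z(r)-m)\frac{dr}{r}=\log\frac{|g|_1}{|w|}.
\end{equation}
If $c\neq 0$, then $|w-c|<1=|w|$, and (\ref{goal}) follows. If $c=0$ and $|g|_1<1$, it follows as well. Finally, let $c=0$ and $|g|_1\geq 1$. Since $|g|_r\leq|w|<1$ for small $r$, we have $|w|<|g|_r<1$ on a non-empty open interval. Then the second inequality in (\ref{jensen}) is strict, and we obtain (\ref{goal}) again.
\end{proof}

\section{Main theorem}\label{secmain}

Let $(F_1,\dots,F_k,\Delta)$ be admissible over $\CC$, and let $\bj$ be arbitrary. We do not assume that $J\leq n$, and so $Z_J$ need not dominate $M$. However, we will prove the following result.

\begin{thm}\label{main}
In the situation as above, the Gysin map
\[\gamma\colon H^i_c(Z_J;\QQ)^{\sgn}\lr H^{i+2J}_c(Z_0;\QQ)^{\sgn}\]
between the sign parts for $W$ is an isomorphism for any $i\geq n+3$.
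\end{thm}

We may assume that $V^\circ\neq\emptyset$. For the proof of Theorem~\ref{main}, we need the following proposition. Let $T$, $t_0$ and $\cP$ be as in Section~\ref{sectan}, and define $\ev\colon V\to\CC$ by $\ev(f):=f(t_0)$.

\begin{prop}\label{core}
For $i>n+\delta(t_0)$, the perverse cohomology ${}^p\mathcal{H}^i(\DR\ev_!\cP)$ is a shifted constant sheaf on $\CC$.
\end{prop}

We prepare two lemmas for it. As before, we take $t_0=0$. The first lemma is a base change theorem for a function which is not proper.

\begin{lem}\label{basechange}
Let $Y\subset V$ be an affine subspace, $w$ an affine function on $Y$, and $\cF$ a $\CC$-constructible complex on $Y$. Assume that there exist $A,\theta,\eta>0$ with the following property. For any $f\in Y$ with $0<|w(f)|<\eta$ and any $\xi\in\MS(\cF)_f$, there is a tangent vector $v$ to $Y$ such that
\begin{equation}\label{tame}
\xi(v)=0,\qquad dw(v)=w(f),\qquad\|v\|\leq A|w(f)|^\theta(1+\|f\|).
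\end{equation}
Then we have
\[(\DR w_*\cF)_0\simeq\DR\Gamma(w^{-1}(0);\cF)\quad\mbox{and}\quad\phi_0(\DR w_*\cF)\simeq\DR\Gamma(w^{-1}(0);\phi_w\cF).\]
\end{lem}

\begin{proof}
Let $\cG$ be either $\cF$ or $\DR\Gamma_{\{\re w\geq 0\}}\cF$. Since $\DR\Gamma_{\{\re z\geq 0\}}\DR w_*\simeq\DR w_*\DR\Gamma_{\{\re w\geq 0\}}$, it suffices to prove the first isomorphism for $\cG$.

We work on the region $0<|w|<\eta$. By (\ref{tame}), no non-zero multiple of $dw$ lies in $\MS(\cF)$. So by (F3), a covector of $\MS(\cG)$ is a covector of $\MS(\cF)$, to which a real multiple of $d\re w$ may be added at the points where $\re w=0$. At such a point, $d\re w$ vanishes on the vectors $v$ of (\ref{tame}). Hence any real covector in $\MS(\cG)_f$ vanishes on some $v$ satisfying the last two conditions of (\ref{tame}). Set
\[h:=|w|^2,\qquad u:=\frac12\log(1+\|f\|^2)+\frac{3A}{\theta}|w|^\theta.\]
For such $v$ we have $dh(v)>0$ and $du(v)\geq-2A|w|^\theta+3A|w|^\theta>0$. Therefore $\pm du\notin\MS(\cG)$, and $dh+\lambda\,du\notin\MS(\cG)$ for any $\lambda\geq 0$.

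The set $Y_R:=\{u\leq R\}\subset Y$ is compact. By (F3) and the above, $dh\notin\MS(\cG_{Y_R})$ on our region. By (F5), the complex $\DR\Gamma(Y_R\cap\{|w|<\epsilon\};\cG)$ does not depend on $\epsilon\in(0,\eta]$. Letting $\epsilon\to 0$ and using compactness, we see that the restriction
\[\DR\Gamma(Y_R\cap\{|w|<\epsilon\};\cG)\lr\DR\Gamma(Y_R\cap w^{-1}(0);\cG)\]
is an isomorphism for all $R$ and $\epsilon\leq\eta$. The interiors of the $Y_R$ exhaust $Y$. Passing to the derived inverse limit over $R$, we obtain $\DR\Gamma(\{|w|<\epsilon\};\cG)\simeq\DR\Gamma(w^{-1}(0);\cG)$ for all $\epsilon\leq\eta$.
\end{proof}

The second lemma describes the vanishing cycles locally. Let $\alpha$ be a branch. We define $V_m=\{f\ |\ \ord_0(f-\alpha)\geq m\}$ for all $m\geq 1$, and set $V_m^*:=V_m\setminus V_{m+1}$. Then $V_1=\ev^{-1}(\alpha(0))$, and $m(f)=m$ on $V_m^*$. By (F1) and (F2), we have
\[\Phi:=\phi_{\ev-\alpha(0)}(\cP^\vee)\in\pD^{\geq n}(V_1).\]

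\begin{lem}\label{local}
Let $f_1\in V_m^*$ be non-exceptional. Then the restriction $\Phi|_{V_m^*}$ lies in $\pD^{\geq n}$ near $f_1$. Moreover, any covector in its micro-support at $f_1$ is the restriction of an element of $L(D^\flat)$ for some $(f_1,D)\in\cD$.
\end{lem}

\begin{proof}
For $f$ near $f_1$, let $b(f)\in\Pol_m$ be the factor of $G_f$ with roots near $0$. Since $f_1$ is not exceptional, we have $m\leq n$. As in the proof of Lemma~\ref{micro}, $b$ is a submersion at $f_1$, and the covectors pulled back by it form $L(t^m)$. Its fiber over $t^m$ is a neighborhood of $f_1$ in $V_m^*$. Moreover, $\ev-\alpha(0)$ is a unit times the constant term of $b$. By (F2), we may use the latter function to compute $\Phi$. Let $Z\subset\Pol_m$ be the closed subset on which the constant term has non-negative real part.

Near $f_1$ we have
\[\cP\simeq\bigoplus_l b^{-1}\cA_l\otimes\cB_l,\]
where $\cA_l$ is the $l$-th exterior power of the sheaf of non-zero roots on $\Pol_m$, and $\cB_l$ is an outer sheaf. For $(f_1,D)\in\cD$ we have $m+\deg D^\flat\leq n$, and hence $L(t^m)\cap L(D^\flat)=0$ by the Chinese remainder theorem. By Lemma~\ref{micro} and (F3), near $f_1$ we obtain
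\[\DR\Gamma_{b^{-1}(Z)}\bigl((b^{-1}\cA_l\otimes\cB_l)^\vee\bigr)
\simeq\DR\mathcal{H}om\bigl(b^{-1}(\cA_l)_Z,\cB_l^\vee\bigr)
\simeq b^{-1}\bigl((\cA_l)_Z^\vee\bigr)\otimes\cB_l^\vee.\]
For the same reason, the inclusion of $V_m^*$ is non-characteristic for $\cB_l$ near $f_1$. Hence
\[\Phi|_{V_m^*}\simeq\bigoplus_lE_l\otimes(\cB_l|_{V_m^*})^\vee\]
near $f_1$, where $E_l$ is the stalk of $(\cA_l)_Z^\vee$ at $t^m$. The assertion on the micro-support now follows from Lemma~\ref{micro} and (F3).

By (F1) we have $(\cB_l|_{V_m^*})^\vee\in\pD^{\geq n-m}$. So it remains to show that $H^i(E_l)=0$ for $i<m$. The sheaf $(\cA_l)_Z$ is conic for the action of $\RR_{>0}$ which scales the roots, and this action contracts $\Pol_m$ to $t^m$. Hence $E_l\simeq\DR\Gamma(\Pol_m;(\cA_l)_Z^\vee)$. By Verdier duality, we have to show that
\[H^i_c(Z;\cA_l)=0\qquad(i>m).\]
This group is the sign part, for the symmetric group $S_l$, of the cohomology $H^i_c$ of
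\[\Bigl\{(y,b_1)\in(\CC^*)^l\times\Pol_{m-l}\ \Big|\ y_1,\dots,y_l\mbox{ are distinct},\ \re\bigl((-1)^ly_1\cdots y_l\,b_1(0)\bigr)\geq 0\Bigr\}.\]
For $l>m$ we have $\cA_l=0$. For $l<m$, the fibers of the projection to $y$ are closed real half-spaces, whose cohomology with compact support vanishes.

Let $l=m$. We may drop the condition that the $y_r$ be distinct, because points fixed by a transposition contribute nothing to the sign part. The resulting space is equivariantly homeomorphic to $[-\pi/2,\pi/2]\times\RR\times\mathbb{T}$, where $\mathbb{T}:=\{y_1\cdots y_m=1\}$. The group $H^s(\mathbb{T};\QQ)$ is the $s$-th exterior power of the standard $(m-1)$-dimensional representation of $S_m$. It contains the sign representation only for $s=m-1$. By Poincar\'e duality, the sign part of $H^*_c(\mathbb{T};\QQ)$ lies in degree $m-1$ as well. So $H^i_c(Z;\cA_m)=0$ for $i\neq m$.
\end{proof}

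\begin{proof}[Proof of Proposition~\ref{core}]
Set $\delta:=\delta(t_0)$. A perverse sheaf on $\CC$ without vanishing cycles is a shifted local system, and hence is constant. So it suffices to show that $H^i(\phi_\beta\DR\ev_!\cP)=0$ for $i>n+\delta$ and all $\beta\in\CC$. By duality, this is equivalent to
\begin{equation}\label{want}
H^i(\phi_\beta\DR\ev_*\cP^\vee)=0\qquad(i<n-\delta).
\end{equation}

Fix $\beta$. Let $\alpha$ be the branch with $\alpha(0)=\beta$ if there is one, and the constant $\beta$ otherwise. We consider two situations.
\begin{enumerate}
\item[(a)] $m=0$, $c=0$, $w=\ev-\beta$, and $\cF=\cP^\vee$ on $V_0=V$.
\item[(b)] $\alpha$ is a branch, $1\leq m<n$, $c\in\CC$, $w$ is the coefficient of $t^m$ in $f-\alpha$, and $\cF=\Phi_m:=\Phi_{V_m^*}$ on $V_m$.
\end{enumerate}
In both, let $f\in V_m$ be non-rigid with $m(f)=m$, and let $\xi\in\MS(\cF)_f$. By Lemma~\ref{micro} or Lemma~\ref{local}, $\xi$ comes from $L(D^\flat)$ for some $(f,D)\in\cD$. Since $f$ is not rigid, the polynomial
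\[v_0:=t^mD^\flat/D^\flat(0)\]
has degree less than $n$. So it is a tangent vector to $V_m$, and we have $\xi(v_0)=0$ and $dw(v_0)=1$. In particular,
\begin{equation}\label{noncrit}
dw\notin\MS(\cF)_f.
\end{equation}
By Lemma~\ref{finite}, if $\eta>0$ is small, then any $f\in V_m$ with $0<|w(f)-c|<\eta$ is non-rigid and satisfies $m(f)=m$. By Proposition~\ref{estimate}, the vector $v:=(w(f)-c)v_0$ satisfies (\ref{tame}) for the function $w-c$. Thus Lemma~\ref{basechange} applies to $\cF$ and $w-c$ in both situations.

From the situation (a) we obtain
\[\phi_\beta\DR\ev_*\cP^\vee\simeq\DR\Gamma(\ev^{-1}(\beta);\phi_{\ev-\beta}\cP^\vee).\]
If $\alpha$ is not a branch, then $m(f)=0$ on $\ev^{-1}(\beta)$. By (\ref{noncrit}), the complex $\phi_{\ev-\beta}\cP^\vee\in\pD^{\geq n}$ is supported on the finite set of rigid points, and (\ref{want}) follows.

Now let $\alpha$ be a branch. The complex $\Phi$ is an iterated extension of the complexes $\Phi_m=\Phi_{V_m^*}$ for $1\leq m\leq N$. So it is enough to show that
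\begin{equation}\label{want2}
H^i(V_m;\Phi_m)=0\qquad(i<n-\delta).
\end{equation}

We first check that $\Phi_m\in\pD^{\geq n-\delta}$. For $m<n$, $V_m^*$ is the complement of a hyperplane in $V_m$, and for $m\geq n$, $V_m$ has at most one point. So by (F1) it suffices to check this on $V_m^*$. Outside the exceptional points, Lemma~\ref{local} gives the stronger bound $\pD^{\geq n}$. Let $f_1\in V_m^*$ be exceptional, so that $\delta=1$. Take a neighborhood of $f_1$ which meets neither $V_{m+1}$ nor the finitely many other exceptional points. On it we have a distinguished triangle
\[\Phi_{V_1\setminus V_m}\lr\Phi\lr\Phi_m\overset{+1}{\lr}.\]
Its first term is an iterated extension of the $\Phi_{m'}$ with $m'<m$. These lie in $\pD^{\geq n}$ on this neighborhood, by Lemma~\ref{local} and (F1). Since $\Phi\in\pD^{\geq n}$, we obtain $\Phi_m\in\pD^{\geq n-1}$ there.

This proves (\ref{want2}) for $m\geq n$. For $m<n$, consider the algebraically constructible complex $\cK:=\DR w_*\Phi_m$ on $\CC$. Since $\Phi_m$ vanishes on $w^{-1}(0)=V_{m+1}$, Lemma~\ref{basechange} in the situation (b) gives
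\[\cK_0\simeq 0,\qquad\phi_c(\cK)\simeq\DR\Gamma(w^{-1}(c);\phi_{w-c}\Phi_m).\]
For $c\neq 0$, the complex $\phi_{w-c}\Phi_m\in\pD^{\geq n-\delta}$ has finite support by (\ref{noncrit}). So $H^i(\phi_c\cK)=0$ for $i<n-\delta$. By Morse theory for the function $|z|$ on $\CC$, the complex $\DR\Gamma(\CC;\cK)$ is an iterated extension of the stalk $\cK_0$ and finitely many $\phi_c(\cK)$ with $c\neq 0$. This proves (\ref{want2}), and completes the proof of Proposition~\ref{core}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Fix $0\leq l<J$. We first show that
\begin{equation}\label{step}
\gamma_l\colon H^{i-2}_c(Z_{l+1})\lr H^i_c(Z_l)
\end{equation}
is an isomorphism on the sign parts for $W_l$ whenever $i\geq n+3+2(J-l)$.

Let $M_l$ be the $(J-l)$-dimensional variety of tuples $(x_{l+1},\dots,x_J)$ with distinct $t$-coordinates, and let $\pi\colon Z_l\to M_l$ be the projection. Let $\cG$ be the cone of the morphism between the sign parts induced by
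\[\DR\pi_!\QQ_{Z_{l+1}}[-2]\lr\DR\pi_!\QQ_{Z_l}.\]
Fix $x\in M_l$, and set
\[T:=\Sigma\cup\{t_{l+2},\dots,t_J\},\qquad t_0:=t_{l+1},\qquad l_i:=\#\{r\leq l\ |\ \iota(r)=i\}.\]
The fiber $\pi^{-1}(x)$ consists of the $f\in V^\circ$ together with distinct roots $t_r\notin T\cup\{t_0\}$ of $F_{\iota(r)}(t,f)$ for $1\leq r\leq l$. If we drop the distinctness, the proper direct image of the constant sheaf to $V$ is $\QQ_{V^\circ}\otimes\bigotimes_r\cR_{\iota(r)}$. Since the curves $C_i$ are disjoint, each added point is fixed by a transposition in $W_l$. So the sign part of the proper direct image from $\pi^{-1}(x)$ is the sheaf $\cP$ of (\ref{defP}). By proper base change, we obtain $\cG_x\simeq\Psi(\DR\ev_!\cP)$, where
\[\Psi(\cK):=\DR\Gamma_c\bigl(\CC;\cK\otimes\mathrm{Cone}(\QQ_{\{X_{l+1}\}}[-2]\to\QQ_{\CC})\bigr).\]

The functor $\Psi$ vanishes on constant sheaves. If $\cK$ is perverse, its stalks lie in degrees $\leq 0$ and $\DR\Gamma_c(\CC;\cK)$ lies in degrees $\leq 1$, so that $\Psi(\cK)$ lies in degrees $\leq 1$. By Proposition~\ref{core}, $\cG_x$ lies in degrees $\leq n+1+\delta(t_0)$. By Lemma~\ref{finite}, for fixed $x_{l+2},\dots,x_J$ we have $\delta(t_0)=0$ for all but finitely many $x_{l+1}$. Hence $\mathcal{H}^i(\cG)=0$ for $i>n+2$, and the support of $\mathcal{H}^{n+2}(\cG)$ has dimension less than $J-l$. It follows that $H^i_c(M_l;\cG)=0$ for $i>n+1+2(J-l)$. This proves the assertion on (\ref{step}).

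Now let $i\geq n+3$ and set $H_l:=H_c^{i+2(J-l)}(Z_l)$. We have shown that each $\gamma_l\colon H_{l+1}\to H_l$ is bijective on the sign parts for $W_l$. If $c\in H_J$ is a sign vector for $W$, then its image in $H_{l+1}$ is a sign vector for $W_l$. So $\gamma$ is injective on the sign part.

Conversely, let $c_0\in H_0$ be a sign vector for $W$. Assume that it is the image of a sign vector $c_l\in H_l$ for $W_l$. Lift $c_l$ to $H_{l+1}$ and apply the sign projector of $W_{l+1}$. Since the map $H_{l+1}\to H_0$ is $W_{l+1}$-equivariant, the resulting vector $c_{l+1}$ still maps to $c_0$. By induction, $\gamma$ is surjective onto the sign part.
\end{proof}

\section{Applications}\label{secapp}

In this section, we apply Theorem~\ref{main} to the values of polynomials over $\Fq[t]$. The implied constants, and the meaning of \textit{large characteristic}, depend only on $n$, on a bound for the degrees of $F$ and $\Delta$, and in Proposition~\ref{level} on $\bj$.

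Let $(F_1,\dots,F_k,\Delta)$ be admissible over $\Fq$. For a monic $a\in\Fq[t]$, let $\rho_i(a)$ be the number of roots of $F_i(t,X)$ in $\Fq[t]/(a)$. We define numbers $\kappa(\bj)$ by
\[E(u_1,\dots,u_k):=\prod_{P\nmid\Delta}\Bigl(1-\sum_{i=1}^k\frac{\rho_i(P)}{|P|}u_i^{\deg P}\Bigr)=\sum_{\bj}\kappa(\bj)u_1^{j_1}\cdots u_k^{j_k}.\]
For $0\neq g\in\Fq[t]$, let $\mu_j(g)$ be the sum of $\mu(a)$ over the monic divisors $a$ of $g$ of degree $j$.

\begin{prop}\label{level}
In large characteristic, we have
\[\sum_{f\in V^\circ(\Fq)}\prod_{i=1}^k\mu_{j_i}(F_i(t,f))=\#V^\circ(\Fq)\,\kappa(\bj)+O(q^{n/2+1}).\]
\end{prop}

\begin{proof}
Fix $k$, the degree of $\Delta$ and a bound for the degrees of the $F_i$. The coefficients of $(F_1,\dots,F_k,\Delta)$ are parametrized by an affine space $S$ over $\ZZ[1/2]$. By Chevalley's theorem, the admissible tuples form a constructible subset of $S$. The equations defining $Z_0$ and $Z_J$ make sense over $S$, and so does $\gamma$, as a morphism between the higher direct images with proper support of $\QQ_2$. These direct images are constructible and commute with base change~\cite{SGA}. In particular, the Betti numbers of the fibers are bounded.

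The admissible points at which the conclusion of Theorem~\ref{main} fails form a constructible subset of $S$. By that theorem and the comparison with classical cohomology, this subset has no point of characteristic zero. So it lies over finitely many primes, which we exclude.

By Deligne's theorem~\cite{Del}, the eigenvalues of Frobenius on $H^i_c$ have absolute value at most $q^{i/2}$. Hence the alternating traces of Frobenius on $H^*_c(Z_J)^{\sgn}$ and on $H^*_c(Z_0)^{\sgn}(J)$ differ by $O(q^{(n+2)/2})$.

As $W$ acts freely, the Grothendieck--Lefschetz formula expresses the trace on a sign part as a sum over the $\Fq$-points of the quotient by $W$, each weighted by the sign of its Frobenius permutation. An $\Fq$-point of $Z_J/W$ is an element $f\in V^\circ(\Fq)$ with squarefree monic divisors $a_i$ of $F_i(t,f)$ of degree $j_i$. Its weight is $(-1)^J\prod_i\mu(a_i)$. An $\Fq$-point of $Z_0/W$ is an element $f\in V^\circ(\Fq)$ with monic polynomials $a_i$ of degree $j_i$ whose product is squarefree and prime to $\Delta$, and with a root of $F_i$ modulo $a_i$ for each $i$. It has the same weight. So the two traces are $(-1)^J$ times the left hand side and $(-1)^J\#V^\circ(\Fq)\kappa(\bj)$.
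\end{proof}

\begin{lem}\label{euler}
Assume that $q\geq 16$ and that each $C_i$ is irreducible over $\Fq$, with $b_i$ geometric components. Set $b:=b_1+\dots+b_k\leq d$. Then
\[E(u)=E_1(u)\prod_{i=1}^k(1-u_i^{b_i}),\]
where $E_1$ is holomorphic and $O(1)$ on the polydisc $|u_i|\leq q^{1/2}/2$. In particular, $\kappa(\bj)=O\bigl((2q^{-1/2})^{J-b}\bigr)$ uniformly in $\bj$.
\end{lem}

\begin{proof}
Let $\zeta_i$ be the zeta function of $C_i$, and set $y_i:=(u_i/q)^{\deg P}$. The closed points of $C_i$ over $P\nmid\Delta$ contribute the factor $1+\rho_i(P)y_i+O(|y_i|^2)$ to $\zeta_i(u_i/q)$. Hence
\[E(u)\prod_i\zeta_i(u_i/q)=\prod_{P\nmid\Delta}\bigl(1+O((4q)^{-\deg P})\bigr)\]
is holomorphic and $O(1)$ on the polydisc. By Weil's theorem,
\[\zeta_i(u/q)^{-1}=(1-u^{b_i})\prod_\omega(1-\omega u/q)^{-1},\]
where there are $O(1)$ numbers $\omega$ and $|\omega|\leq q^{1/2}$. This gives the first assertion. The second follows from Cauchy's estimate.
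\end{proof}

\begin{proof}[Proof of Theorem~\ref{intro1}]
Replacing $X$ by $X+f_0$, we may assume that $I=V(\Fq)$. In large characteristic, $F$ is separable over $\Fq(t)$. Let $\Delta$ be the product of the primes dividing the leading coefficient or the discriminant of $F$ with respect to $X$. Then $\deg\Delta=O(1)$, the tuple $(F_1,\dots,F_k,\Delta)$ is admissible, and Lemma~\ref{euler} applies.

If $f\notin V^\circ$ contributes to the sum, then some $F_i(t,f)$ is a constant times a power of a prime dividing $\Delta$. The degree and the leading coefficient of $F_i(t,f)$ are fixed, so there are only $O(1)$ such $f$. No prime of $\Fq[t]$ divides $F$, and hence $\rho(P)\leq d$ for all $P$. By inclusion--exclusion over the divisors of $\Delta$, we obtain
\begin{equation}\label{Vcirc}
\#V^\circ(\Fq)=q^n\prod_{P\mid\Delta}\Bigl(1-\frac{\rho(P)}{|P|}\Bigr)+O(1).
\end{equation}

Set $L:=N+2n+d$. For $g\neq 0$ of degree at most $N$ we have $\Lambda(g)=-\sum_{j\leq L}j\mu_j(g)$. Applying Proposition~\ref{level} to the finitely many $\bj$ with all $j_i\leq L$, we get
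\[\sum_{f\in I}\prod_i\Lambda(F_i(t,f))=\#V^\circ(\Fq)\,(-1)^k\sum_{j_1,\dots,j_k\leq L}j_1\cdots j_k\,\kappa(\bj)+O(q^{n/2+1}).\]
By Lemma~\ref{euler} we have $\kappa(\bj)=O(q^{-(J-d)/4})$. So extending the last sum to all $\bj$ changes it by $O(q^{-n/2})$. Since $E$ is divisible by $\prod_i(1-u_i)$, we have
\[(-1)^k\sum_{\bj}j_1\cdots j_k\,\kappa(\bj)=(-1)^k\frac{\partial^kE}{\partial u_1\cdots\partial u_k}(1,\dots,1)=\lim_{u\to 1}\frac{E(u,\dots,u)}{(1-u)^k}.\]
For $P\nmid\Delta$ we have $\rho(P)=\sum_i\rho_i(P)$. Thus for $0<u<1$,
\[\frac{E(u,\dots,u)}{(1-u)^k}=\prod_{P\nmid\Delta}\Bigl(1-\frac{\rho(P)u^{\deg P}}{|P|}\Bigr)\prod_P\Bigl(1-\frac{u^{\deg P}}{|P|}\Bigr)^{-k}.\]
We may assume that $q>d$. Up to a series which converges absolutely and uniformly for $0\leq u\leq 1$, the logarithm of this product is $\sum_ms_mu^m$, where
\[s_m:=q^{-m}\sum_{\deg P=m,\ P\nmid\Delta}(k-\rho(P))=\frac1m\Bigl(k-\sum_{i\colon b_i\mid m}b_i\Bigr)+O(q^{-m/2})\]
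by Weil's theorem. The expression in the last parentheses is periodic in $m$ with mean zero, so $\sum s_m$ converges. Hence the product defining $\fS$ converges, and by Abel's theorem the limit above is obtained by setting $u=1$ in the product. Together with (\ref{Vcirc}), this gives the main term $\fS q^n$.
\end{proof}

We denote by $N_i$ the common degree of the polynomials $F_i(t,f)$ for $f\in I$.

\begin{cor}\label{count}
In the situation of Theorem~\ref{intro1}, and in large characteristic, the number of $f\in I$ such that $F_1(t,f),\dots,F_k(t,f)$ are all irreducible is
\[\frac{\fS\,q^n}{N_1\cdots N_k}+O(q^{n/2+1}).\]
\end{cor}

\begin{proof}
We keep the notation of the previous proof. It suffices to show that there are $O(q^{n/2})$ elements $f\in V^\circ(\Fq)$ for which some $F_i(t,f)$ is a constant times a proper power of a prime. For such $f$, the polynomial $D:=\gcd(G_f,G_f')$ has degree at least $N_i/2\geq n/2$, by (\ref{degn}).

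In characteristic greater than $N$, the monic polynomials of degree $N$ whose roots have given multiplicities form a smooth variety, whose tangent vectors at $G$ are divisible by $\gcd(G,G')$. By (A1), the Zariski tangent vectors at $f$ to its inverse image in $V^\circ$ are divisible by $D$. So the $f$ in question lie in $O(1)$ varieties of bounded degree and of dimension at most $n/2$.
\end{proof}

Finally, we consider Chowla's conjecture. For large $q$, the bound $O(q^{n-1/2})$ for the following sum is due to Carmon--Rudnick~\cite{CR} for $F_i=X+h_i$, and to Entin~\cite{En1} for general $F_i$ under mild conditions.

\begin{cor}\label{chowla}
In the situation of Theorem~\ref{intro1}, and in large characteristic, we have
\[\sum_{f\in I}\mu(F_1(t,f))\cdots\mu(F_k(t,f))=O(q^{n/2+1}).\]
\end{cor}

\begin{proof}
We again take $I=V(\Fq)$, and choose $\Delta$ as above. Group the non-zero terms according to the polynomials $g_i:=\gcd(F_i(t,f),\Delta)$ and the remainder $f_1$ of $f$ modulo $a:=\mathrm{lcm}(g_1,\dots,g_k)$. Since $f_1$ is a root of $F$ modulo $a$, there are $O(1)$ groups. If $n^*:=n-\deg a\leq 0$, the group has at most one term.

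Otherwise set $F_i^*:=F_i(t,f_1+aX)/g_i\in\Fq[t,X]$. The tuple $(F_1^*,\dots,F_k^*,\Delta)$ is admissible for $n^*$, and its curves are isomorphic to the $C_i$. Up to sign, the sum over our group is the left hand side of Proposition~\ref{level} for this tuple, with $j_i:=\deg F_i^*(t,f)$. Applying (\ref{degn}) to each geometric component, we get $J\geq bn^*$, and so $J-b\geq n^*-1$. By Lemma~\ref{euler}, the main term in Proposition~\ref{level} is $O(q^{(n^*+1)/2})$.
\end{proof}

\begin{rem}
Let $h\neq 0$ have degree less than $n$ and exactly $a_h$ distinct roots in $\Fq$. For the pair $(X,X+h)$ we have $\fS=1+(a_h-1)q^{-1}+O(q^{-2})$. So for $n\geq 5$ and in large characteristic, Theorem~\ref{intro1} gives
\[\frac{1}{q^n}\sum_{f\ \mathrm{monic},\ \deg f=n}\Lambda(f)\Lambda(f+h)=1+\frac{a_h-1}{q}+O(q^{-3/2}).\]
This is the formula of \cite[Conjecture~1]{GS} for the von Mangoldt function. Corollary~\ref{chowla} gives it for the M\"obius function. That conjecture also concerns other factorization functions and small characteristic, which we do not treat.
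\end{rem}

\begin{rem}\label{sharp}
For $F=X$ and $n\geq 2$, the variance formula of Keating--Rudnick~\cite{KR} shows that the error in Theorem~\ref{intro1} has order $q^{n/2}$ in mean square over the monic $f_0$ of a fixed degree greater than $n+2$. So the exponent cannot be less than $n/2$. Moreover, by \cite[Theorem~1.2]{BSS}, for $q\equiv 1\pmod 3$ the number of monic cubics $f$ such that $f$ and $f+1$ are irreducible is
\[\frac19\bigl(q^3+(c_q^2-3)q^2-2q\bigr),\]
where $c_q\sqrt q$ is the trace of Frobenius of the elliptic curve $x^3=y(y-1)$. This differs from $\fS q^3/9$ by $(c_q^2-2)q^2/9+O(q)$, which has order $q^2$ for infinitely many primes $q$. Hence the exponent $n/2+1$ cannot be replaced, for all $n$, by $n/2+c$ with $c<1/2$.
\end{rem}

\end{document}
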